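# Balanced Allocations with Arbitrary Service Times: Asymptotic Independence at Every Load

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ first-in-first-out servers at load $\lambda<1$, where each arriving job joins the shortest of $d$ randomly sampled queues. For general service times, the analysis of this process rests on an ansatz of Bramson, Lu and Prabhakar: in equilibrium, any fixed number of queues become independent as $n\to\infty$. They proved it for service times with decreasing hazard rate, and for small loads (below $1/4$) under a second moment assumption.

We prove the ansatz for *every* service time distribution with finite mean and *every* load $\lambda=1-\varepsilon$, provided that $e\,d(d+1)\lambda^d<1$. Thus $(2+o(1))\,\varepsilon^{-1}\log\varepsilon^{-1}$ choices suffice, whatever the distribution. For every $d\ge2$, we also prove it at all loads up to $0.434$.

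The number of choices is optimal up to a factor of $2+o(1)$. For every large $d$, there are a load with $2<d\lambda^d<e$ and a bounded service time distribution for which the queues stay correlated.

## 1 Introduction

### Motivation

Giving each job to the least loaded of $d\ge2$ random servers balances the load far better than a single random choice does [ABKU99]. A long-standing question is how much of this theory survives when the load information is inaccurate [MRS01]. Los and Sauerwald [LS22] answered it for several kinds of noisy and delayed comparisons in the balls-into-bins model.

When jobs are also served, the model itself creates noise. The dispatcher compares numbers of jobs, whereas the true load of a server is its unfinished work. For exponential service times this does no harm, because the queue lengths form a Markov chain. That case, the *supermarket model*, is well understood [VDK96, M01, LM07]. For other distributions, the error in a comparison depends on the progress of the current services, and hence on the history of the whole system.

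Bramson, Lu and Prabhakar [BLP10] proposed to handle general service times through the ansatz that queues are asymptotically independent in equilibrium. This reduces the network to a single queue, whose tail can then be computed [BLP13]. Their proof for decreasing hazard rates [BLP12] uses a monotone coupling, and it does not cover deterministic, Erlang or log-normal service times. We ask two questions:

1. Can the ansatz be proved at high load with no assumption on the service times?
2. If so, how many choices does this take?

### Further Related Work

Foss and Chernova [FC98] proved that the process is stable for all $\lambda<1$, and Bramson [B11] obtained bounds that are uniform in $n$. For general distributions, [BLP12, Theorem 2.3] proves the ansatz under conditions that require a finite second moment and $\lambda<1/4$. Foss and Stolyar [FS17] proved asymptotic independence for the Join-Idle-Queue policy when $\lambda<1/2$.

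Aghajani and Ramanan [AR19] derived the limit of the process on finite time intervals. Agarwal and Ramanan [AgR20] constructed an invariant state of this limit and proved that it is unique for $d=2$. They left open whether the equilibria converge to it. Oscillating mean-field limits are known for other queueing networks [RSV09].

### Our Contribution

Our main result, Theorem 2.1, answers the first question positively. If $e\,d(d+1)\lambda^d<1$, then the ansatz holds for all service time distributions with finite mean, including lattice distributions and those with infinite variance.

Theorem 2.2 answers the second question up to a factor of two. Let $\lambda^*(d)$ be the largest number such that the ansatz holds for all distributions at all loads below $\lambda^*(d)$. The two theorems give
$$(1-o(1))\,\frac{\log d}{d}\ \le\ 1-\lambda^*(d)\ \le\ (2+o(1))\,\frac{\log d}{d}.$$
We also show that the equilibrium of the limiting queue is unique for all $d$, all loads and all distributions.

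### Our Techniques

The limit of the equilibria is a stationary process that could be random, and we must show that it is constant. We study the rate $k(t)$ at which services start.

Once $k$ is prescribed, the remaining dynamics preserve order and mass, for any service time distribution. As for conservation laws [CT80], this gives an $L^1$ estimate. What is left is a single feedback loop through the fraction of busy servers, whose gain can be of order $d$. We control it by a weak-type inequality that is uniform in the distribution. Its proof borrows the idea of an equilibrium potential, which here is the occupancy of a loss system run backwards in time.

For the lower bound, we reduce the dynamics to a delay equation that is unstable at small amplitudes and stable at large ones. We then compare the costs of leaving and of returning to the fixed point, in the spirit of Freidlin and Wentzell [FW84].

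### Organization

Section 2 defines the process and states the results. Section 3 treats the limit $n\to\infty$. Section 4 proves asymptotic independence, and Section 5 proves the lower bound. Section 6 lists open problems.

## 2 Our Setting

> **$d$-Choice supermarket process.**
> *Parameters:* $n$ servers, $d\ge2$, a rate $\alpha$, and a distribution $G$ on $(0,\infty)$, with load $\lambda:=\alpha\int x\,G(dx)<1$.
> *Iteration:* Jobs arrive in a Poisson process of rate $\alpha n$. Each job samples $d$ servers uniformly at random and joins one with the fewest jobs, breaking ties at random. Each server works in first-in-first-out order. Service times are independent with law $G$.

The process has a unique equilibrium [FC98, B11]. We always run it in equilibrium, for all $t\in\mathbb R$. The *state* of a server is its queue length $X_i$, together with the age and the residual time of the current service. Let $S^n_\ell(t)$ be the fraction of servers with at least $\ell$ jobs.

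For a sequence $1=S_0\ge S_1\ge\dots\ge0$, put
$$F_\ell:=\alpha S_\ell^d,\qquad r_\ell:=\alpha\sum_{i=0}^{d-1}S_\ell^{\,i}S_{\ell+1}^{\,d-1-i},\qquad\text{so that}\quad r_\ell\,(S_\ell-S_{\ell+1})=F_\ell-F_{\ell+1}.\tag{2.1}$$
A server with $\ell$ jobs receives jobs at rate $r_\ell\le\alpha d$, evaluated at $S^n(t)$. This is exact for sampling with replacement. Sampling without replacement changes the rates by $O(1/n)$, which affects none of our arguments.

An *equilibrium environment* is a stationary law of a single queue with arrival rates $r_\ell$, where $S_\ell$ is the probability of at least $\ell$ jobs under that same law.

> **Ansatz** [BLP10, BLP13]. There is a unique equilibrium environment. For every $j$, the joint state of $j$ given servers converges in total variation, as $n\to\infty$, to $j$ independent copies of it.

**Theorem 2.1.** *The equilibrium environment exists and is unique for all $d\ge2$, all $G$ and all $\lambda<1$. The ansatz holds for all $G$ if*
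$$e\,d(d+1)\,\lambda^d<1\qquad\text{or}\qquad\lambda<(\sqrt{13}-1)/6=0.434\ldots$$

**Theorem 2.2.** *For every sufficiently large $d$, there are a load $\lambda$ with $2<d\lambda^d<e$, a distribution $G$ with bounded support and a smooth density, and an $\varepsilon>0$, such that for all large $n$,*
$$\max_{\ell\le1/\varepsilon}\ \mathrm{Cov}\big(\mathbf 1_{X_1\ge\ell},\mathbf 1_{X_2\ge\ell}\big)\ge\varepsilon .$$

| Service times | Range | Ansatz | Reference |
|---|---|---|---|
| decreasing hazard rate | $\lambda<1$ | holds | [BLP12] |
| finite second moment | small $\lambda$, below $1/4$ | holds | [BLP12] |
| arbitrary | $\lambda\le0.434$ | holds | Theorem 2.1 |
| arbitrary | $\lambda\le1-(2+o(1))\frac{\log d}d$ | holds | Theorem 2.1 |
| a bounded distribution | $\lambda=1-(1+o(1))\frac{\log d}d$ | fails | Theorem 2.2 |

## 3 Notation and Preliminaries

We write $\bar G(a):=G((a,\infty))$ and $(\bar G*v)(t):=\int_0^\infty\bar G(a)v(t-a)\,da$. Throughout this section, $d$ and $\alpha$ are fixed.

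**Lemma 3.1 (Tightness; cf. [B11]).** *Consider a family of systems with uniformly integrable service times and loads bounded away from $1$. The state of a server is tight over the family. The probability that a server is busy throughout an interval of length $T$ tends to $0$ uniformly as $T\to\infty$.*

*Proof.* Let $P_\ell:=\mathbf ES^n_\ell$ and $\ell\ge2$. Arrivals that find at least $\ell$ jobs at a given server occur at rate at most $\alpha P_\ell$. In equilibrium, services that start with at least $\ell$ jobs present occur at the same rate. So such a service is in progress with probability at most $\lambda P_\ell$. A service longer than $a$ is in progress with probability $\alpha\int_{(a,\infty)}x\,G(dx)$.

If neither event occurs and $X_i\ge\ell+M$, then at least $M$ jobs arrived in the last $a$ time units. Hence $P_{\ell+M}\le\lambda P_\ell+\varepsilon_M$, where $\varepsilon_M\to0$ uniformly. So the state and the workload are tight.

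Choose $W$ such that the workload exceeds $W$ with probability at most $\varepsilon$. Inspect the server at times spaced $W+1$ apart. With probability at least $1-2\varepsilon$, the workload is at most $W$ at half of the inspections. After each such inspection, the server empties before the next one with conditional probability at least $e^{-\alpha d(W+1)}$. ∎

**Solutions.** Given time-dependent tails $S=(S_\ell(t))$, define $r_\ell(t)$ by (2.1). Let $X^s$ be the length of a queue with these arrival rates that starts at time $s$ with one new job and is stopped when it empties. We call a continuous $S$ a *solution* if, for all $t\in\mathbb R$ and $\ell\ge1$,
$$S_\ell(t)=\int_{-\infty}^t r_0(s)\,(1-S_1(s))\ \mathbf P(X^s(t)\ge\ell)\,ds.\tag{3.1}$$
Note that $r_0(1-S_1)=\alpha-F_1$. In this definition we allow $G$ to have an atom at $0$.

**Typical outcomes.** We give each server a Poisson process of unit intensity on $\mathbb R\times[0,\alpha d]$. A point $(t,\xi)$ is an arrival if its mark $\xi$ is at most the current arrival rate of that server. Service times are drawn when services start. The *input* of a server after time $s$ consists of its later points and its later service times. Given the history up to $s$, the $n$ inputs are independent and identically distributed.

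We compactify the state space by allowing infinite coordinates. A sequence of outcomes, one for each $n$, is *typical* if the following holds for every integer $s$. The empirical law of the pairs (state at $s$, input after $s$) is asymptotically the product of its first marginal and the law of an input.

Typicality can be tested with countably many bounded continuous functions. By Hoeffding's inequality, each test fails by a fixed margin with probability $e^{-\Omega(n)}$. A diagonal argument therefore gives:
$$\text{typical outcomes can be chosen from any events of probability }e^{-o(n)}.\tag{3.2}$$

**Lemma 3.2.** *Suppose that the service laws converge weakly to a law $G$ with $G(\{0\})<1$, and take typical outcomes. Along a subsequence, $S^n$ converges almost everywhere to some $S$, and the empirical law of the states at each integer $s$ converges to some $\mu_s$.*

*Let $q(s,t)$ be the probability that a queue with rates $r_\ell(\cdot)$, started from $\mu_s$, is busy throughout $[s,t]$. For all but countably many $t$, this is the limiting fraction of servers that are busy throughout $[s,t]$. If $q(s,t)\to0$ as $s\to-\infty$ for every $t$, then $S$ is a solution and $S^n_\ell\to S_\ell$ locally uniformly.*

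*Proof.* The increase of $S^n_\ell$ over $(t,t']$ is at most the fraction of servers with a point in that interval, which is at most $\alpha d(t'-t)+o(1)$. By Helly's theorem, along a subsequence, $S^n(t_n)\to S(t)$ whenever $t_n\to t$ and $t$ lies outside a countable set. The laws $\mu_s$ exist by compactness.

Pick a server uniformly at random. Its state at $s$ and its input after $s$ converge in law to an independent pair. Its evolution up to $t$ is decided by finitely many comparisons: marks against rates, and completion times against $t$ and against the next arrival time. For $t$ outside a countable set, almost surely none of these is a tie in the limit. So the limit is the queue $X$ with rates $r_\ell(\cdot)$ started from $\mu_s$, and $S_\ell(t)=\mathbf P(X(t)\ge\ell)$. This also identifies $q(s,t)$.

Now split according to the start of the current busy period. For almost every $t$, the part of the integral (3.1) over $[s,t]$ differs from $S_\ell(t)$ by at most $q(s,t)$. This part is continuous in $t$, and $q(s,t)$ is non-increasing in $t$. Letting $s\to-\infty$ gives (3.1) and continuity. Locally uniform convergence follows from the bound on the increase of $S^n_\ell$. ∎

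**Densities.** In a solution, busy periods start at a bounded rate. So the services that start with at least $\ell$ jobs present have a density $U_\ell(t)$ in time. We write $k:=U_1$. With $\partial:=\partial_t+\partial_a$, define $\sigma_\ell(t,a)$ by
$$\sigma_1(t,a)=k(t-a),\qquad\sigma_\ell(t,0)=U_\ell(t),\qquad\partial\sigma_\ell=r_{\ell-1}\,(\sigma_{\ell-1}-\sigma_\ell)\quad(\ell\ge2).\tag{3.3}$$
This is the density of services begun at $t-a$ that would have at least $\ell$ jobs present at time $t$, if they lasted that long.

Suppose that $G$ has no atom at $0$, and let $D_\ell$ be the density of completions with at least $\ell$ jobs present. Then
$$S_\ell=\int_0^\infty\!\bar G(a)\sigma_\ell\,da,\qquad D_\ell=\int\!\sigma_\ell\,G(da),\qquad U_\ell=D_{\ell+1}\ \ (\ell\ge2),\qquad k=\alpha-F_1+D_2.\tag{3.4}$$
These are the hydrodynamic equations of [AR19], written for densities.

## 4 Asymptotic Independence for All Service Times

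In this section $G$ has mean $1$, so $\alpha=\lambda$.

### 4.1 Proof Outline of Theorem 2.1

A *stationary solution* is a random solution whose law is invariant under time shifts and which has $\mathbf ES_1=\lambda$. Since $S_1=\bar G*k$, it also has $\mathbf Ek=\lambda$. We put
$$v:=\lambda-k,\qquad Z:=S_1-\lambda=-\bar G*v,\qquad x:=\mathbf Ev^+=\mathbf Ev^-.$$
By (3.4),
$$v=\big(F_1-\lambda^{d+1}\big)+\big(\lambda^{d+1}-D_2\big).\tag{4.1}$$
Lemma 4.2 bounds the second term in terms of $x$, and Lemma 4.4 handles the first. Together they force $x=0$. Lemma 4.3 then shows that the whole solution is constant.

### 4.2 Comparison with the Equilibrium

The following recursion is that of [AgR20]. We include the proof because $G$ need not have a density.

**Lemma 4.1.** *Equations (3.3) and (3.4) are satisfied by time-independent functions $\sigma^*_\ell(a)$ with $\sigma_1^*=\lambda$, $D^*_{\ell+1}=\lambda(S^*_\ell)^d$, $\sigma^*_{\ell}(0)>\sigma^*_{\ell+1}(0)$ and $S^*_\ell\to0$.*

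*Proof.* Suppose that a non-decreasing $\sigma^*_{\ell-1}$ has been constructed. For $s\in[0,S^*_{\ell-1}]$, solve $\sigma'=r\,(\sigma^*_{\ell-1}-\sigma)$ with $\sigma(0)=\lambda s^d$, where $r$ is the rate (2.1) of the pair $(S^*_{\ell-1},s)$. Then $\sigma$ is non-decreasing and $0\le\sigma\le\sigma^*_{\ell-1}$. By the intermediate value theorem, some $s$ satisfies $s=\int\bar G\sigma$. This defines $\sigma^*_\ell$ and $S^*_\ell$.

Integration by parts and (2.1) give $D^*_\ell=\sigma(0)+\int\bar G\sigma'=\lambda(S^*_{\ell-1})^d$. If $\sigma^*_{\ell-1}(0)>\sigma^*_\ell(0)$, then $S^*_{\ell-1}>S^*_\ell$, so the strict inequalities follow by induction. Finally, by the differential equation, $\sigma^*_\ell$ decreases to a constant function. Hence $S^*_\infty=\lambda(S^*_\infty)^d$, and so $S^*_\infty=0$. ∎

Given a stationary solution, let $\underline\sigma_\ell:=\min(\sigma_\ell,\sigma^*_\ell)$. Define $\underline S_\ell$ and $\underline D_\ell$ by the integrals in (3.4), and $\underline r_\ell$ by (2.1).

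**Lemma 4.2.** *For all $\ell\ge2$ we have $\mathbf E\underline D_\ell\ge\lambda\,\mathbf E\underline S_{\ell-1}^d$. Consequently,*
$$\mathbf E\big(\lambda^{d+1}-D_2\big)^+\le d\lambda^d\,x.$$

*Proof.* The derivative of a minimum agrees almost everywhere with the derivative of the smaller function. The rates (2.1) are increasing in $S$, and $\underline\sigma_{\ell-1}\ge\underline\sigma_\ell$. Therefore
$$\partial\underline\sigma_\ell\ge\underline r_{\ell-1}\,(\underline\sigma_{\ell-1}-\underline\sigma_\ell).\tag{4.2}$$
Also $\underline\sigma_\ell(t,0)=\min(D_{\ell+1},D^*_{\ell+1})\ge\underline D_{\ell+1}$. Integrating along a service and using stationarity,
$$\mathbf E\underline D_\ell=\mathbf E\underline\sigma_\ell(t,0)+\mathbf E\!\int_0^\infty\!\bar G(a)\,\partial\underline\sigma_\ell\,da\ \ge\ \mathbf E\underline D_{\ell+1}+\lambda\,\mathbf E\big(\underline S_{\ell-1}^d-\underline S_\ell^d\big).\tag{4.3}$$
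Since $\underline S_\ell\le S^*_\ell\to0$, summing over the levels gives the first claim.

Next, $\min(D_2,\lambda^{d+1})\ge\underline D_2$ and $\underline S_1=\lambda-\bar G*v^+$. By convexity,
$$\mathbf E\big(\lambda^{d+1}-D_2\big)^+\le\lambda^{d+1}-\lambda\,\mathbf E\big(\lambda-\bar G*v^+\big)^d\le d\lambda^dx.\qquad∎$$

**Lemma 4.3.** *If $x=0$, then $S\equiv S^*$ almost surely.*

*Proof.* We have $\sigma_1=\sigma^*_1$, and $D_2=D^*_2$ by (4.1). Suppose inductively that $\sigma_{\ell-1}=\sigma^*_{\ell-1}$ and $D_\ell=D^*_\ell$. By Lemma 4.2,
$$D^*_\ell\ge\mathbf E\underline D_\ell\ge\lambda(S^*_{\ell-1})^d=D^*_\ell.$$
So (4.3) is an equality, and (4.2) is an equality at almost all ages with $\bar G(a)>0$. Also $\underline D_\ell=D_\ell=D^*_\ell$, so $\underline\sigma_\ell=\sigma_\ell=\sigma^*_\ell$ at $G$-almost every age.

The function $w:=\sigma_\ell-\underline\sigma_\ell\ge0$ then satisfies
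$$\partial w=(r_{\ell-1}-\underline r_{\ell-1})(\sigma^*_{\ell-1}-\underline\sigma_\ell)-r_{\ell-1}w,$$
and it vanishes at some positive age. The first term on the right is non-negative, so it must vanish up to that age. Its second factor is positive at small ages, by Lemma 4.1. Hence $r_{\ell-1}=\underline r_{\ell-1}$ almost everywhere, that is, $S_\ell=\underline S_\ell$.

The same argument applied to $\sigma^*_\ell-\underline\sigma_\ell$ gives $S^*_\ell=\underline S_\ell$. Thus $\sigma_\ell=\sigma^*_\ell$. At age $0$ this says $D_{\ell+1}=D^*_{\ell+1}$, which completes the induction. ∎

### 4.3 A Distribution-Free Weak-Type Inequality

The first term of (4.1) is large only when $Z$ is large. The next lemma bounds the probability of that event using only the times at which $Z$ is small.

**Lemma 4.4.** *Let $v\le1$ be any integrable stationary process with mean $0$, and let $Z:=-\bar G*v$. Then, for every $s>0$,*
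$$s\cdot\mathbf P(Z>s)\le\mathbf E\big[v^+;\,Z\le s\big].$$

*Proof.* Fix $M,T>0$ and let $I:=\{t\in[0,T]:Z(t)>s\}$. Given $v$, consider one server without a waiting room that runs *backwards* in time. It is empty at time $T$. It is offered jobs with law $G$ at rate $M$ during $I$, and none at other times.

Let $h(t)\in[0,1]$ be the probability that this server is busy at time $t$. It accepts jobs at rate $\nu:=M\,\mathbf 1_I\,(1-h)$, and
$$h(t)=\int_0^\infty\bar G(a)\,\nu(t+a)\,da.$$
Therefore $\int h=\int\nu$ and $\int hv=\int\nu\,(\bar G*v)=-\int\nu Z$. Since $Z>s$ wherever $\nu>0$,
$$s\int\nu\ \le\ \int_0^T(1-h)\,v-\int_0^Tv-\int_{-\infty}^0hv.\tag{4.4}$$

For $b>0$ we have $h(-b)\le M\int_b^{b+T}\bar G$. This bound is deterministic, and its integral over $b$ is $o(T)$ because $G$ has finite mean. So the last term of (4.4) has expectation $o(T)$, and $\int\nu=\int h\le T+o(T)$. It follows that $\int_I(1-h)=\frac1M\int\nu\le T/M+o(T)$. Hence
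$$\int\nu\ge\int_Ih\ge|I|-\frac TM-o(T),\qquad\int_0^T(1-h)\,v\le\int_{[0,T]\setminus I}v^++\frac TM+o(T).$$
Insert these bounds into (4.4), take expectations and divide by $T$. Then let $T\to\infty$, and finally $M\to\infty$. ∎

### 4.4 Completing the Proof of Theorem 2.1

**Step 1: every stationary solution equals $S^*$.** The first term of (4.1) is $\varphi(Z)$, where $\varphi(z):=\lambda((\lambda+z)^d-\lambda^d)$ is convex and increasing. Since $\mathbf EZ^+\le\mathbf Ev^-=x$, Lemma 4.2 gives
$$\mathbf E\big[v^+;\,Z\le s\big]\le\Big(\frac{\varphi(s)}s+d\lambda^d\Big)\,x.\tag{4.5}$$
Take $s=\lambda/d$. The bracket then equals $d\lambda^d(1+1/d)^d\le e\,d\lambda^d$. Since $v\le\lambda$, Lemma 4.4 gives
$$x\le\mathbf E\big[v^+;\,Z\le s\big]+\lambda\,\mathbf P(Z>s)\le(1+d)\,\mathbf E\big[v^+;\,Z\le s\big]\le e\,d(d+1)\lambda^d\,x.$$
So $x=0$ under the first condition of the theorem.

For the second condition, take $s=1-\lambda$, so that $Z\le s$ always. Then (4.5) reads $x\le(\lambda+\dots+\lambda^d+d\lambda^d)\,x$. For $\lambda\le1/2$, this factor is non-increasing in $d\ge2$. It is thus at most $\lambda+3\lambda^2<1$, and again $x=0$. In both cases Lemma 4.3 applies.

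**Step 2: $S^n\to S^*$ in probability.** View $S^n$ as a random element of the weak\* compact unit ball of $L^\infty(\mathbb R\times\mathbb N)$. By Skorokhod's representation theorem, every subsequence has a further subsequence and a coupling under which, almost surely,

- $S^n$ converges and the outcomes are typical;
- for all integers $s<t$, the fraction of servers busy throughout $[s,t]$ converges.

By Lemma 3.1, these limiting fractions tend to $0$ as $s\to-\infty$. By Lemma 3.2, the limit of $S^n$ is a solution. It is stationary, and $\mathbf ES_1=\lim\mathbf ES^n_1=\lambda$. By Step 1 it equals $S^*$.

**Step 3: the equilibrium environment.** This step holds for every $\lambda<1$. By (3.3) and (3.4), the law with age densities $\bar G\sigma^*_\ell$ is stationary for the queue with rates $r^*$. So it is an equilibrium environment.

Conversely, in any equilibrium environment the queue empties at arbitrarily early times, as in the proof of Lemma 3.1. Its tails therefore form a constant solution. Services start at the total arrival rate, which is $\lambda$ by (2.1). So the tails are $S^*$, by Lemma 4.3. The queue with rates $r^*$ regenerates when it empties, so its stationary law is unique.

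**Step 4: total variation.** Fix $j$ servers and $T>0$. From their states at time $-T$, run $j$ queues with the same inputs and the rates $r^*$. Since $S^*_\ell\to0$, the convergence in Step 2 is uniform in $\ell$. So these queues agree with the true ones on $[-T,0]$ with probability $1-o(1)$.

Given their initial states, the $j$ queues are independent. Their first emptying times are tight, by Lemma 3.1 and because $r^*_\ell\to0$. Afterwards they regenerate, with cycles that have finite mean and contain an exponential idle period. By the renewal theorem, their law at time $0$ tends in total variation to the product law as $T\to\infty$, uniformly in $n$. ∎

## 5 Lower Bound

### 5.1 Proof Outline of Theorem 2.2

Most jobs will be very short, and the others will have length about $1$. A server that starts a long job has the shortest queue among the busy servers. So extra jobs sent to busy servers go mainly to such servers, and wait for about one time unit. The long jobs among them then occupy a server for one more unit. These two delays make the system oscillate once $d\lambda^d$ reaches about $3\pi/4$.

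**Parameters.** Let $u:=1-e^{-2}$ and $\beta:=(e^2-7)/4>0$. We first choose a large integer $A$, then a small $L>0$, and then let $d\to\infty$. Constants $C$, and those in $O(\cdot)$, may depend on $A$ but not on $L$ or $d$. Constants $c>0$ may also depend on $L$. Until Section 5.6, $o(1)$ refers to $d\to\infty$ and is uniform over times, levels and solutions. Put
$$\kappa:=\tfrac{3\pi}4\big(1-\tfrac{\beta L}4\big),\qquad m:=L^{-d},\qquad p:=1-\tfrac1m,\qquad K:=\lfloor\kappa m/d\rfloor,$$
$$\lambda^d:=1-p^{K-1}(1-u/m),\qquad\alpha:=\lambda m.$$
Then $d\lambda^d\to\kappa$, $\lambda\to1$ and $F_\ell=\lambda(S_\ell/L)^d$.

We analyze solutions for the law $G_0$ with mass $p$ at $0$ and mass $1/m$ at $1$. Only at the end do we pass to nearby laws on $(0,\infty)$.

A *kicked* solution is one in which all Poisson points in $[0,1]\times[3m,3m+\eta]$ are deleted, where $0<\eta\le L$. The rates in (3.1) are reduced accordingly. Whenever we use the equations below, $r_0>4m$ and $r_\ell<3m$ for $\ell\ge1$. So the kick only removes arrivals at idle servers, at the total rate $\chi:=\eta(1-S_1)\mathbf 1_{[0,1]}$. Without a kick, $\eta=0$.

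**Equations.** From now on $k$, $U_\ell$, $D_\ell$ and $\sigma_\ell$ count long services only. Then (3.3) holds, $S_\ell=\int_0^1\sigma_\ell\,da$ and $D_\ell=\sigma_\ell(\cdot,1)$. After a completion, the first long job is the $i$-th waiting job with probability $p^{i-1}/m$. So, for $\ell\ge2$,
$$mU_\ell=\sum_{i\ge1}p^{i-1}D_{\ell+i},\qquad mk=\lambda m-F_1-\chi+\sum_{i\ge1}p^{i-1}D_{1+i},\tag{5.1}$$
$$S_\ell'=F_{\ell-1}-F_\ell-D_\ell+U_\ell.\tag{5.2}$$
We also write $\rho_\ell:=dF_\ell/S_\ell$, so that $\rho_{\ell+1}\le r_\ell\le\rho_\ell$.

### 5.2 The Fixed Point

Let $S^*$ be any constant solution with $S^*_\ell\to0$. Let $T_\ell$ be the time that a pure birth chain with rates $r^*_j$ takes to go from $1$ to $\ell$. Put $\theta_\ell:=\sum_{j=2}^\ell1/\rho^*_j$.

**Lemma 5.1.** *We have $S^*_1=k^*=\lambda$, and:*

1. *For $\ell\le K$, $F^*_\ell=(1+o(1))(K-\ell+u)$, and both $\theta_\ell$ and $\mathbf ET_\ell$ equal $1-S^*_\ell+o(1)$.*
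2. *For fixed $i\ge0$, $S^*_{K-i}\to L$ and $\sigma^*_{K-i}\to\mathbf 1_{[1-L,1]}$ in $L^1$.*
3. *$r^*_K\to2/L$, $S^*_K-S^*_{K+1}\to uL/2$ and $S^*_{K+2}\to0$. Moreover, $\sigma^*_K-\sigma^*_{K+1}\to e^{-2(a-1+L)/L}\,\mathbf 1_{[1-L,1]}(a)$ in $L^1$.*

*Proof.* We omit the stars. Summing (5.2) over the levels gives
$$F_\ell=\sum_{j>\ell}p^{j-\ell-1}D_j\qquad(\ell\ge1).\tag{5.3}$$
So $k=S_1=\lambda$, and $U_\ell=F_\ell/m=O(1/d)$ for $\ell\ge2$. Hence $F_{\ell-1}-F_\ell=D_\ell-O(1/d)\le1$.

Let $K'$ be the last level with $F_\ell\ge u/2$. Then $F_{K'}\le1+u/2$ and $S_{K'}\to L$. Since $\sigma_\ell$ increases with age, $D_\ell\ge S_\ell\ge L-o(1)$ for $\ell\le K'$. Thus $r_\ell\ge dF_{\ell+1}\ge cd\,(K'-\ell)$ for $\ell<K'$. In particular, $\mathrm{Var}\,T_\ell=o(1)$ for $\ell\le K'$, and the increments of $\mathbf ET_\ell$ are $o(1)$.

We have $D_\ell\ge\lambda\,\mathbf P(T_\ell\le1)$. So, as long as $\mathbf ET_\ell\le1-L/2$, Chebyshev's inequality gives $D_j=1-o(1)$ for all $j\le\ell$. Then
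$$\mathbf ET_\ell=\sum_{j<\ell}\frac{S_j-S_{j+1}}{F_j-F_{j+1}}=1-S_\ell+o(1)\le1-L+o(1).$$
By induction, this holds for all $\ell\le K'$. The interlacing of $r$ and $\rho$ gives $\theta_\ell=\mathbf ET_\ell+o(1)$.

Put $i=K'-\ell+1$ and $z=cdi/2$. Then $\log\mathbf Ee^{z(T_\ell-\mathbf ET_\ell)}\le z^2\sum_{j<\ell}r_j^{-2}\le i$. Hence, with a smaller $c$,
$$\mathbf P(T_\ell>1)\le e^{-cd(K'-\ell+1)}.\tag{5.4}$$
So $\sum_{\ell\le K'}(\lambda-D_\ell)=o(1)$. Now (5.3) for $\ell=1$ and the definition of $\lambda$ give
$$\lambda m\,(p^{K-1}-p^{K'-1})+p^{K'-1}F_{K'}=u+o(1).$$
The left side is at least $1-o(1)$ if $K'>K$, and at most $u/2+o(1)$ if $K'<K$. Hence $K'=K$ and $F_K\to u$, which proves (1). Statement (2) follows from $0\le\sigma_\ell(a)-\lambda\mathbf P(T_\ell\le a)\le U_2$.

By (5.3), $\sigma_{K+1}\le D_{K+1}\le F_K$. With (2), this gives $S_{K+1}\le uL+o(1)$. Hence $S_{K+2}\le D_{K+2}\le F_{K+1}\le e^{-cd}$, $D_{K+1}\to u$ and $r_K=O(1/L)$. By (3.3), $\sigma_{K+1}(1-L+b)=1-e^{-r_Kb}+o(1)$ for $0\le b\le L$. Taking $b=L$ gives $r_KL\to2$, and (3) follows. ∎

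The prefix $\delta$ will denote the difference between a solution and $S^*$. We put
$$y:=\delta F_1,\qquad Q:=\sum_{\ell\ge2}S_\ell,\qquad J:=K-4A,\qquad H:=K+20A.$$
A solution is *confined* at time $t$ if
$$|y(t)|\le A,\qquad|\delta F_\ell(t)|\le A+1\ \ (2\le\ell\le J),\qquad S_H(t)\le L/2.\tag{5.5}$$
In that case $F_\ell\ge F^*_\ell/2$ for $\ell\le J$, and $|\delta F_\ell|\le6A$ for all $\ell$. Also $\rho_1=(\kappa+o(1))m$. The solution $S^*$ is itself confined.

### 5.3 A Delay Equation

Define
$$(\mathcal L_xy)(t):=y(t)+\kappa\int_0^x\big(y(t-a)-y(t-1-a)\big)\,da.$$
This operator multiplies Laplace transforms by $\Delta_x(z):=1+\kappa(1-e^{-z})(1-e^{-xz})/z$.

**Lemma 5.2.** *There are absolute constants $\gamma\in(0,1]$ and $C_0$ such that the following hold for small $L$ and bounded $y$.*

1. *$\sup_{t\le t_0}|y|\le(C_0/L)\sup_{t\le t_0}|\mathcal L_1y|$.*
2. *$\Delta_{1+\beta L}$ has a zero $z_+=3\pi i/2+O(L)$ with positive real part. If $|\mathcal L_{1+\beta L}\,y|\le Me^{-\gamma t}+b$ on $\mathbb R$, then $|y|\le C_0(Me^{-\gamma t}+b/L)$ on $\mathbb R$.*

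*Proof.* First let $x=1$ and let $\kappa$ vary. A zero $i\omega$ with $\omega>0$ satisfies $i\omega=4\kappa\sin^2(\omega/2)e^{-i\omega}$. So $e^{-i\omega}=i$ and $\omega=2\kappa$, which first happens at $\kappa=3\pi/4$ and $\omega_0=3\pi/2$. Zeros with $\mathrm{Re}\,z\ge0$ satisfy $|z|\le4\kappa$, and there are none for small $\kappa$. By continuity, at $\kappa=3\pi/4$ the only zeros in some half-plane $\mathrm{Re}\,z\ge-2\gamma$ are $\pm i\omega_0$.

Differentiate the logarithm of $\kappa(1-e^{-z})(1-e^{-xz})/z=-1$ at $z=i\omega_0$. With $\tau:=1+1/\omega_0$, this gives
$$(1-i\tau)\,\mathrm dz=\mathrm d\log\kappa-\tfrac{\omega_0}2(1+i)\,\mathrm dx,\qquad\text{so}\qquad\mathrm{Re}\,\mathrm dz=\frac{\mathrm d\log\kappa+\mathrm dx/2}{1+\tau^2}.$$
The zero is thus simple. For our $\kappa$, it moves to a point $z_0$ with real part $\mp\beta L/(4+4\tau^2)+O(L^2)$. The sign is negative for $x=1$ and positive for $x=1+\beta L$.

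Subtract from $1/\Delta_x$ the constant $1$ and the principal parts at $z_0$ and $\bar z_0$. The remainder is holomorphic and $O(1/(1+|z|))$ on $\mathrm{Re}\,z\ge-2\gamma$, uniformly for small $L$. By the Paley–Wiener theorem and Cauchy–Schwarz, it is the transform of a function $R$ on $[0,\infty)$ with $\int e^{\gamma t}|R|$ uniformly bounded.

On the imaginary axis, $1/(z-z_0)$ is the transform of $e^{z_0t}\mathbf 1_{t>0}$ if $\mathrm{Re}\,z_0<0$, and of $-e^{z_0t}\mathbf 1_{t<0}$ if $\mathrm{Re}\,z_0>0$. So $\mathcal L_x$ is inverted on bounded functions by a point mass plus an integrable kernel. Both claims follow from the form of this kernel. ∎

We now fix $A:=\lceil40C_0\rceil+3$.

### 5.4 Stability at Large Amplitudes

We first show that the low levels only delay the signal $y$.

**Lemma 5.3.** *Let $\ell_0\in\{J,K\}$ and $w>0$. Suppose that on $[t-3,t]$ the solution is confined and $m|\delta U_\ell|\le w$ for all $\ell\ge1$. Suppose also that on this interval, $F_\ell\ge F_\ell^*/2$ and $|\delta F_\ell|\le w$ for $\ell\le\ell_0$. Then, for $\ell\le\ell_0$:*

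1. *$|\delta\sigma_\ell(s,a)|\le\Gamma_\ell(a)$ for $s\in[t-2,t]$, where $\int_0^1\Gamma_\ell=o(1)w$ and $\sum_{\ell\le\ell_0}\Gamma_\ell(1)=o(1)w$.*
2. *$\delta F_\ell(t)=y(t-\theta_\ell)+o(1)w$, and $\displaystyle\sum_{\ell=2}^{\ell_0}\delta S_\ell(t)=\int_0^{1-L}y(t-a)\,da+o(1)w$.*

*Proof.* Let $\varepsilon_j:=2\min(w,6A)/F^*_{j+1}$ for $j<\ell_0$. The rates $r_j$ and $\rho_{j+1}$ lie within factors $e^{\pm\varepsilon_j}$ of their values at $S^*$.

*First statement.* Fix a starting level. Both the true passage time to $\ell$ and the one at $S^*$ lie stochastically between $T(1)$ and $T(-1)$. Here $T(z)$ is a sum of independent exponential variables with rates $e^{z\varepsilon_j}r^*_j$. So the probabilities of reaching $\ell$ by age $a$ differ by at most
$$\mathbf P(T(-1)>a)-\mathbf P(T(1)>a).$$
The integral of this bound over $a$ is at most $C\sum_j\varepsilon_j/r^*_j=o(1)w$.

The Fisher information of the exponential variables in the parameter $z$ is at most $\sum_j\varepsilon_j^2\le Cw^2$. By Cauchy–Schwarz, $|\frac{\mathrm d}{\mathrm dz}\mathbf P(T(z)>1)|\le Cw\,\mathbf P(T(-1)>1)^{1/2}$ for $|z|\le1$. The proof of (5.4) applies to $T(-1)$. So at $a=1$ the bound is at most $Cwe^{-cd(K-\ell+1)}$.

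Now average over the starting levels of $S^*$. The probability of reaching $\ell$ increases with the starting level. So, by summation by parts, the change in the starting densities adds at most $\max_j|\delta U_j|\le w/m$. Since $K/m=o(1)$, statement (1) follows.

*Second statement.* We have $y'(s)=\rho_1(\delta k(s)-\delta k(s-1))$, so $|y'|\le6w$ on $[t-2,t]$. By (5.2),
$$\delta F_\ell'=\rho_\ell\,(\delta F_{\ell-1}-\delta F_\ell-\delta D_\ell+\delta U_\ell).$$
Run a chain backwards in time from level $\ell$ at time $t$, moving from $j$ to $j-1$ at rate $\rho_j$. Stop it at level $1$ or at time $t-2$. Then $\delta F_\ell(t)$ is the expectation of $\delta F$ at the stopping point, up to an error of at most
$$\sum_{j\le\ell}\ \sup_{[t-2,t]}\big(|\delta D_j|+|\delta U_j|\big)=o(1)w.$$
By the same comparison of rates as above, with probability $1-o(1)$ the chain reaches level $1$ after time $\theta_\ell+o(1)$. This gives the formula for $\delta F_\ell$.

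Finally, $\delta S_\ell=(1+O(1/F^*_\ell))\,\delta F_\ell/\rho^*_\ell$, and $\sum_{\ell\le K}1/(\rho^*_\ell F^*_\ell)=o(1)$. So $\sum\delta S_\ell$ is, up to $o(1)w$, a Riemann sum with mesh $o(1)$ over $[0,\theta_{\ell_0}]$. Since $\theta_{\ell_0}\to1-L$, statement (2) follows. ∎

**Lemma 5.4.** *Suppose that a solution, kicked or not, is confined on $(-\infty,t_0]$. Then on this interval:*

1. *All inequalities in (5.5) are strict.*
2. *$\big|\delta Q(t)-\int_0^1y(t-a)\,da\big|\le7L$.*
3. *$\sum_\ell2^{(\ell-K)^+}|\delta D_\ell|\le C$ and $\sum_{\ell>K}2^{\ell-K}\sigma_\ell\le C$.*
4. *If $|y(t-1+L)|\le1/20$, then $F_\ell(t)\ge F^*_\ell/2$ for all $\ell\le K$, and $S_{K+1}(t)\le(1-1/C)L$.*

*Proof.* **Step 1: high levels.** For $\ell\ge H$ we have $r_\ell\le\alpha d(L/2)^{d-1}=o(1)$. Let $V(j):=2^{(j-H)^+}\mathbf 1_{j\ge1}$. During a long service, $\mathbf EV(X^s)$ grows by a factor of at most $1+o(1)$. A completion at least halves it, since from a level at most $H$ the queue empties with probability $1-o(1)$. Summing over the possible starts of the current busy period gives
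$$\sum_jV(j)\,(\sigma_j-\sigma_{j+1})\le3.$$
This proves the second bound in (3). With (5.1), it also gives $k=1+o(1)$ and $\sum_{\ell>J}U_\ell=o(1)$.

**Step 2: low levels.** Let $w:=A+1+m\sup_{t\le t_0}\max_\ell|\delta U_\ell|$, which is finite. By Lemma 5.3, $\sum_{\ell\le J}|\delta D_\ell|=o(1)w$. By (5.1) and Step 1, $w\le C+o(1)w$. So $w\le C$, which proves (3) and $|y'|\le C$.

Lemma 5.3 now gives $|\delta F_\ell|\le A+o(1)$ for $\ell\le J$. It also gives $F_J=f+o(1)$, where $f(t):=4A+u+y(t-1+L)$.

**Step 3: the levels above $J$, from above.** The function $\partial\sum_{\ell>J}\sigma_\ell$ is non-negative, and its integral over the ages is $F_J$. Follow each service back to time $t-L$ or to its start. This gives
$$\sum_{\ell>J}S_\ell(t)\le\int_0^{1-L}\sum_{\ell>J}\sigma_\ell(t-L,a)\,da+o(1)+\int_{t-L}^tF_J\ \le\ Lf(t)+CL^2.$$
The first integral is $o(1)$ by Lemma 5.1(2), Lemma 5.3(1) and Step 1. Since $S_\ell$ decreases in $\ell$, we get $S_\ell\le(Lf+CL^2)/(\ell-J)$. This gives $S_H<L/3$ and the bound on $S_{K+1}$ in (4).

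**Step 4: the levels above $J$, from below.** Let $\varepsilon:=1/(200A)$. Suppose that $F_{\ell-1}\ge b$ on a time window, where $9/8+\varepsilon\le b\le6A$. By (5.2), $S_\ell$ grows at rate at least $\varepsilon/2$ while $F_\ell<b-1-\varepsilon$. During that time $S_\ell\le2L$. So $F_\ell\ge b-1-\varepsilon$ on the window, except in its first $4L/\varepsilon$ time units.

For small $L$ we have $F_J\ge f(t)-\varepsilon$ on $[t-CL,t]$. Iterating over at most $6A$ levels, we obtain for $\ell>J$ that
$$F_\ell(t)\ge f(t)-(\ell-J)-\tfrac18\qquad\text{whenever}\quad f(t)-(\ell-J)\ge\tfrac14.$$
This completes (4). Each such level has $S_\ell\ge L-o(1)$. With Step 3, we get $|\sum_{\ell>J}S_\ell-Lf|\le3L$. Subtracting the same estimate for $S^*$ and using Lemma 5.3(2) proves (2).

**Step 5: closing the loop.** Summing (5.2) over the levels and using (5.1) gives $mk=\lambda m-Q'-\chi$. Also $S_1=\int_{t-1}^tk$ and $y=(\kappa+o(1))\,m(S_1-\lambda)$. With $\psi(t):=\kappa\int_{t-1}^t\chi$, we obtain
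$$y(t)+\kappa\big(\delta Q(t)-\delta Q(t-1)\big)+\psi(t)=o(1)\,|y(t)|.\tag{5.6}$$
By (2), $|\mathcal L_1y|\le15\kappa L+o(1)\le40L$. Lemma 5.2(1) gives $|y|\le40C_0<A$, which completes (1). ∎

By (1) and continuity, *a solution that is confined on some half-line $(-\infty,t_0]$ is confined on $\mathbb R$.*

### 5.5 Instability at Small Amplitudes

At small amplitudes, the discreteness of the top level lengthens one of the two delays by $\beta L$.

**Lemma 5.5.** *Consider a solution confined on $\mathbb R$. Let $w(t)$ be bounded away from $0$, with $\log w$ $1$-Lipschitz. If $|y|\le w$ and $\chi\le w$, then*
$$|\mathcal L_{1+\beta L}\,y+\psi|\le CL\,\min(1,L+w)\,w.$$

*Proof.* By (5.6), it suffices to prove the same bound for $\delta Q(t)-\int_0^{1+\beta L}y(t-a)\,da$. Call $t$ *small* if $w(t)\le e^{-5}/20$. At other times, the bound follows from Lemma 5.4(2). Define
$$N:=1+\sup_t\frac1{w(t)}\Big(\sum_\ell2^{(\ell-K)^+}|\delta D_\ell|+\max_{\ell\le K}|\delta F_\ell|+\frac1L\max_{\ell>K}|\delta S_\ell|\Big).$$
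The bracket is always at most $C$. So $N$ is finite, and the times that are not small contribute at most $C$ to it.

Fix a small time $t$, and write $\approx$ for equality up to $o(1)Nw(t)$. The conclusions of Lemma 5.4(4) hold on $[t-4,t]$.

**Step 1: levels up to $K$.** By (5.1), $m|\delta U_\ell|\le CNw$ for all $\ell$, and $\sum_{\ell>K}2^{\ell-K}|\delta U_\ell|\approx0$. So Lemma 5.3 applies with $\ell_0=K$ at every $s\in[t-1,t]$. It gives $\sum_{\ell\le K}|\delta D_\ell|\approx0$, $\delta S_K\approx0$, and
$$\delta F_\ell(s)\approx y(s-\theta_\ell)\ \ (\ell\le K),\qquad\sum_{\ell=2}^K\delta S_\ell(s)\approx\int_0^{1-L}y(s-a)\,da.\tag{5.7}$$

**Step 2: level $K+1$.** On $[t-1,t]$, Lemma 5.4(4) gives $r_K\le C/L$ and $\delta F_{K+1}\approx0$. By (2.1),
$$\delta r_K\cdot(S^*_K-S^*_{K+1})\approx g:=\delta F_K+r_K\,\delta S_{K+1}.$$
By (3.3),
$$\partial\,\delta\sigma_{K+1}=-r_K\,\delta\sigma_{K+1}+r_K\,\delta\sigma_K+\delta r_K\,(\sigma^*_K-\sigma^*_{K+1}).$$
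The middle term is negligible by Lemma 5.3(1). Let $\phi$ be the probability density on $[1-L,1]$ that is proportional to $e^{-2a/L}$. Lemma 5.1(3) gives
$$\delta\sigma_{K+1}(t,a)\approx\int_0^ag(t-b)\,\phi(a-b)\,e^{-\int_{t-b}^tr_K}\,db.\tag{5.8}$$
Integrate over $a$. With $\Phi(b):=(1-e^{-2(1-b/L)})/u\le1$, we get
$$\delta S_{K+1}(t)\approx\int_0^Lg(t-b)\,\Phi(b)\,e^{-\int_{t-b}^tr_K}\,db.\tag{5.9}$$

The total weight of $\delta S_{K+1}$ on the right of (5.9) is at most $1-\exp(-\int_{t-L}^tr_K)\le1-e^{-C}$. So $N_1:=\sup|\delta S_{K+1}|/(Lw)$ satisfies
$$N_1\le C+(1-e^{-C})\,e^LN_1+o(1)N.$$
For small $L$, this gives $N_1\le C+o(1)N$. By (5.8), also $|\delta\sigma_{K+1}|\le(C+o(1)N)\,w$.

**Step 3: higher levels.** For $\ell>K$ we have $r_\ell\le e^{-cd}$ and $|\delta r_\ell|\le e^{-cd}Nw$. Apply Gronwall's inequality to (3.3), using Lemma 5.4(3) for $\sigma^*$. This gives $\sum_{\ell\ge K+2}2^{\ell-K}|\delta\sigma_\ell(t,a)|\approx0$.

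Steps 1 to 3 show that $N\le C+o(1)N$. Hence $N\le C$, and $|y'|\le Cw$ at all times.

**Step 4: the extra delay.** At small times we now have $|r_K-2/L|\le(Cw+o(1))/L$ on $[t-L,t]$. So (5.9) becomes
$$\delta S_{K+1}(t)=\int_0^L\Big(y(t-1)+\frac2L\,\delta S_{K+1}(t-b)\Big)\Phi(b)\,e^{-2b/L}\,db+O\big(L(L+w)w\big).$$
We have $\int_0^L\Phi(b)e^{-2b/L}\,db=LI$, where $I:=\frac12-e^{-2}/u$. Moreover, $2I<0.7$ and
$$\frac I{1-2I}=\frac{e^2-3}4=1+\beta.$$
Therefore $\Xi(t):=\delta S_{K+1}(t)-(1+\beta)L\,y(t-1)$ satisfies
$$|\Xi(t)|\le0.7\sup_{[t-L,t]}|\Xi|+CL(L+w)w.$$
This inequality is trivial at times that are not small. Taking the supremum of $|\Xi|/((L+w)w)$ gives $|\Xi|\le CL(L+w)w$. Adding (5.7) and Step 3, and using $|y'|\le Cw$, proves the claim. ∎

**Lemma 5.6.** *There is $b_0>0$ with the following properties.*

1. *An unkicked solution that is confined on $\mathbb R$ and has $\limsup_{t\to\infty}|y|\le2b_0$ has $y\equiv0$.*
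2. *A kicked solution that equals $S^*$ on $(-\infty,0]$ has $\limsup_{t\to\infty}|y|>2b_0$.*

*Proof.* In both cases the solution is confined on $\mathbb R$. Suppose that $\limsup|y|\le2b_0$. Put $\eta':=\eta(1-\lambda)$, so that $\chi=(1+o(1))\eta'$ on $[0,1]$.

Lemma 5.5 applies to $w=Me^{-\gamma t}+b$ with $b=3b_0$ and some finite $M$. For any admissible pair $(M,b)$, it gives
$$|\mathcal L_{1+\beta L}\,y+\psi|\le CLMe^{-\gamma t}+CL(L+b)b.\tag{5.10}$$
By Lemma 5.2(2), $|y|\le C(\eta'+LM)e^{-\gamma t}+C(L+b)b$. If $L$ and $b_0$ are small, we may thus replace $(M,b)$ by $(C\eta'+M/2,\ b/2)$. Iterating gives $|y|\le C\eta'e^{-\gamma t}$. For $\eta=0$, this proves (1).

In case (2), (5.10) gives $|\mathcal L_{1+\beta L}\,y+\psi|\le CL\eta'e^{-\gamma t}$ in the limit. All these functions vanish for $t<0$. The Laplace transform of $\mathcal L_{1+\beta L}\,y$ vanishes at $z_+$, so $|\hat\psi(z_+)|\le CL\eta'$. But
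$$|\hat\psi(z_+)|=(1+o(1))\,\kappa\eta'\,\Big|\frac{1-e^{-z_+}}{z_+}\Big|^2\ge\frac{\eta'}{10}.$$
This is a contradiction for small $L$. ∎

### 5.6 Completing the Proof of Theorem 2.2

Fix $A$, $L$ and a large $d$. Say that a law $G$ on $(0,\infty)$ is *$\varepsilon$-close* if it has mass $p$ on $(0,\varepsilon]$ and mass $1-p$ on $[1-\varepsilon,1+\varepsilon]$. We claim that for some $\varepsilon>0$, every $\varepsilon$-close $G$ and every $n\ge1/\varepsilon$ satisfy
$$\max_{\ell\le1/\varepsilon}\mathrm{Var}\,S^n_\ell\ge\varepsilon.$$
The claim implies the theorem. By exchangeability, this variance equals the covariance in Theorem 2.2 up to $O(1/n)$. We may take $G$ smooth, with load as close to $\lambda$ as we wish, and $2<\kappa<e$.

Suppose that the claim fails. Then there is a sequence of systems with $n\to\infty$ and $G_n\to G_0$, in which every $S^n_\ell$ converges in probability to a constant $S^*_\ell$. All service times are at most $2$. By Lemma 3.1, $S^*_\ell\to0$.

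We will check the hypothesis of Lemma 3.2 through the following criterion:

> (★) If the laws $\mu_s$ for $s<0$ are tight on finite states, and at negative times all rates above some fixed level are at most $1/100$, then $q(s,t)\to0$ as $s\to-\infty$.

Indeed, the queue drifts down above that level, and below it the queue empties within a bounded time with probability bounded away from $0$.

Choose typical outcomes with $S^n(t)\to S^*$ at all rational $t$. By (★), $S^*$ is a constant solution, so Sections 5.2 to 5.5 apply to it. We define $y$ and confinement for $S^n$ by the same formulas, and call a time *loud* if $|y|>b_0$.

**Step 1: leaving the fixed point is cheap.** For integers $T\ge j\ge1/L$, let $\mathcal E(j,T)$ be the event that:

- $[-j,0]$ contains no loud time, and $|S^n_\ell(0)-S^*_\ell|\le1/j$ for all $\ell\le j$;
- $[j,T]$ contains a loud time, and the system is confined from time $0$ up to the first such time $\tau$.

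Let $\eta=1/j$. Condition on the event that no server has a point in $[0,1]\times[3m,3m+\eta]$. This event has probability $e^{-\eta n}$ and is independent of the history up to time $0$. Under the conditioning, the inputs remain independent and identically distributed, so Lemma 3.2 applies and yields kicked solutions.

For some $T=T_j$, the conditional probability of $\mathcal E(j,T)$ is at least $1/2$ for all large $n$. Otherwise we could choose typical outcomes outside $\mathcal E(j,T)$, with $T\to\infty$ and with $S^n\to S^*$ at rational times $t\le0$. By (★), they converge locally uniformly to a kicked solution that equals $S^*$ on $(-\infty,0]$. This solution is strictly confined by Lemma 5.4, and it has $|y|>2b_0$ at some time after $j$ by Lemma 5.6. So the outcomes eventually lie in $\mathcal E(j,T)$, a contradiction.

Now let $j\to\infty$ so slowly with $n$ that $T=T_j\le n$ and the above bound holds. Then $\mathcal E:=\mathcal E(j,T)$ has unconditional probability $e^{-o(n)}$.

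**Step 2: stationarity forces an early return.** On $\mathcal E$, let $\zeta$ be the infimum of the times $t\ge\tau$ such that either confinement fails at $t$, or $(t,t+j]$ contains no loud time.

Put $R:=\lceil2/\mathbf P(\mathcal E)\rceil$. If both $\mathcal E$ and its shift by $2iT$ occur, where $i\ge1$, then $\zeta\le2iT$. So the shifts of $\mathcal E\cap\{\zeta>2RT\}$ by $0,2T,\dots,2(R-1)T$ are pairwise disjoint. By stationarity, each has probability at most $1/R\le\mathbf P(\mathcal E)/2$.

Since $2RT=e^{o(n)}$, there is an integer $t_n\ge j$ with
$$\mathbf P\big(\mathcal E\cap\{t_n\le\zeta<t_n+1\}\big)=e^{-o(n)}.$$

**Step 3: the limit cannot return.** Shift time by $t_n$. By (3.2), we may choose typical outcomes in the last event. We may also assume that $\zeta$ converges to some $\zeta_\infty\in[0,1]$.

We verify (★). Let $\Pi_i(s',s]$ count the points of server $i$ in $(s',s]$ with mark at most $1/100$, and put
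$$Y_i(s):=\sup_{s'\le s}\big(\Pi_i(s',s]-(s-s')/4\big).$$
These variables are finite and independent over $i$, and their law depends on none of $i$, $s$ and $n$. As in (3.2), we may require that their empirical law converges to this law at each integer $s$.

The system is confined on $[-t_n,0)$. There, a server with at least $H$ jobs accepts only points counted by $\Pi_i$, and it completes a job at least every $2$ time units. Hence, for $s<0$,
$$X_i(s)\le H+1+Y_i(s)+\big(X_i(-t_n)-(s+t_n)/4\big)^+.$$
The queue lengths at time $-t_n$ are tight by the definition of $\mathcal E$, and $t_n\to\infty$. So (★) applies.

By Lemma 3.2, the outcomes converge locally uniformly to an unkicked solution. It is confined up to $\zeta_\infty$, and hence strictly confined on $\mathbb R$. So for large $n$, confinement does not fail near $\zeta$. Thus $\zeta$ is a limit of loud times, and it is followed by $j$ time units without a loud time.

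In the limit, $|y(\zeta_\infty)|\ge b_0$, and $|y|\le b_0$ on $(\zeta_\infty,\infty)$. This contradicts Lemma 5.6(1). ∎

## 6 Conclusions

We proved that at every load, a number of choices that depends only on the load makes the queues asymptotically independent for all service time distributions. The critical load satisfies $1-\lambda^*(d)=\Theta(\log d/d)$.

Two questions remain. The first is the leading constant, which our bounds place between $1$ and $2$. The second is whether $\lambda^*(2)=1$. Our lower bound needs a large $d$, and for two choices our proof of independence stops at load $0.434$.
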